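\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\BB}{\mathcal B}
\newcommand{\UU}{\mathcal U}
\newcommand{\NN}{\mathcal N}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Nn}{\mathbb N}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Convex billiards without horseshoes]{Convex billiards without horseshoes have infinite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

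\begin{abstract}
We prove that, in every dimension, the convex bodies whose billiard map has a horseshoe are dense in the $C^\infty$ and in the real-analytic topology. The remaining bodies form a set of infinite codimension. We also show that every positively curved body other than an ellipsoid has a linear image whose billiard has positive topological entropy.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The billiard map of a convex body in $\Rr^{d+1}$, $d\geq1$, takes one reflection of a freely moving point to the next. Bessa, Del Magno, Lopes Dias, Gaiv\~ao and Torres~\cite{BDLGT} proved that this map has a horseshoe for a $C^2$-open and $C^2$-dense set of smooth convex bodies. Their proof of density uses a Franks' lemma, and this ties it to the $C^2$ topology. Here we give a variational argument that works in the smooth and analytic topologies, and for whole families of bodies at once.

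Let $S\subset\Rr^{d+1}$ be the unit sphere. For $r\in\{2,3,\dots,\infty,\omega\}$, let $\BB^r$ be the set of $C^r$ embeddings $\phi\colon S\to\Rr^{d+1}$ whose image $\Gamma_\phi$ bounds a convex body $Q_\phi$ and has positive definite second fundamental form. We identify embeddings with bodies. For $r=\omega$ we fix any $\varrho>0$ and use the Banach space of maps with a bounded holomorphic extension to
$$
\Big\{z\in\Cc^{d+1}\colon \sum z_j^2=1,\ \|\operatorname{Im}z\|<\varrho\Big\},
$$
with the supremum norm. In all cases $\BB^r$ is open in $C^r(S,\Rr^{d+1})$.

We write $f_\phi$ for the billiard map. A \emph{horseshoe} is a nontrivial hyperbolic basic set, that is, an infinite, transitive and locally maximal compact hyperbolic set. Let $P_n(\phi)$ be the number of fixed points of $f_\phi^n$ in the interior of the phase space. We call $\phi$ \emph{robustly chaotic} if there is $h>0$ such that
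$$
h_{top}(f_\psi)\geq h\quad\text{and}\quad \limsup_{n\to\infty}\frac1n\log P_n(\psi)\geq h
$$
for every $\psi\in\BB^2$ with $Q_\psi$ close enough to $Q_\phi$ in the \emph{Hausdorff} distance. The curvatures of the two bodies need not be close.

The following is our main theorem.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and $r\in\{2,3,\dots,\infty,\omega\}$. The set $\UU\subset\BB^r$ of bodies that have a horseshoe and are robustly chaotic is $C^2$-open and $C^r$-dense.

Moreover, its complement has infinite codimension: for every $n$, each continuous map $[0,1]^n\to\BB^r$ is a uniform limit, in the $C^r$ topology, of continuous maps $[0,1]^n\to\UU$.
\end{theorem}

Thus in a generic family with any finite number of parameters, \emph{every} member has a horseshoe.

The complement of $\UU$ is not empty, since it contains the balls. The strongest statement one could hope for is that only ellipsoids have zero entropy. This is an entropy version of the Birkhoff conjecture, and we do not prove it. We do prove that a body is an ellipsoid if all its linear images have zero entropy.

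\begin{theorem}\label{thm:affine}
Let $Q\in\BB^2$ be a body that is not an ellipsoid.
\begin{enumerate}
\item There is $T\in\GL(d+1,\Rr)$ such that $TQ$ is robustly chaotic.
\item If $d=1$ and $Q$ is analytic, then $TQ$ has a horseshoe and is robustly chaotic for an open and dense set of $T\in\GL(2,\Rr)$.
\end{enumerate}
\end{theorem}

The proofs start from the diameters of the body, its longest chords. A diameter $[a,b]$ carries two sequences of reflection points, $\dots abab\dots$ and $\dots baba\dots$, which differ by one unit of time. A polygon that passes from one to the other must lose length. Minimizing this loss produces a connecting orbit, and the fundamental group of $S$ plays no role. We call these orbits minimal transitions.

A body is \emph{separated} if it has finitely many diameters and no two of their endpoints are joined by a continuum made of such endpoints and of reflection points of minimal transitions (Definition~\ref{def:sep}). Theorem~\ref{thm:main} follows from the next two results.

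\begin{theorem}\label{thm:criterion}
Every separated body in $\BB^2$ is robustly chaotic.
\end{theorem}

Choose polynomial maps $e_1,e_2,\dots$ whose restrictions form a basis of the space of polynomial maps $S\to\Rr^{d+1}$. Scale them so that $\|e_j\|\leq2^{-j}$ on the ball of radius $j$ in $\Cc^{d+1}$. Give $[-1,1]^\Nn$ the uniform product probability, and for $t\in[-1,1]^\Nn$ define the entire map
$$
u_t=\sum_{j\geq1}t_je_j .
$$

\begin{theorem}\label{thm:random}
Let $F$ be a finite-dimensional vector space of analytic maps $S\to\Rr^{d+1}$. For almost every $t$, every body in $(u_t+F)\cap\BB^2$ is separated and has a horseshoe.
\end{theorem}

The main difficulty in Theorem~\ref{thm:random} is that degenerate diameters cannot be avoided in families, so the diameter need not be hyperbolic. We first show that the set of minimal transitions is countable, by an estimate that does not need hyperbolicity. We then glue transitions to obtain infinitely many orbits that hit the boundary orthogonally, and show that only finitely many of them can be degenerate. Applied once, this gives a hyperbolic periodic orbit. Applied again, it gives a transverse homoclinic orbit.

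For $d=1$, the density of horseshoes among smooth tables is well known~\cite{Cheng,CKP,XZ}. Baldom\'a, Florio, Leguil and Seara~\cite{BFLS} recently proved it for analytic tables, with transverse homoclinic orbits for every rational rotation number. They also obtain generic positive entropy for trigonometric polynomial tables. Theorem~\ref{thm:affine}(2) shows that linear perturbations are enough to create a horseshoe, unless the table is an ellipse. The planar Birkhoff conjecture is treated in the preprint~\cite{OAI} under the hypothesis that caustics foliate a collar of the boundary, which is not known to follow from zero entropy.

For $d\geq2$, homoclinic orbits to the diameter of a perturbed ellipsoid were studied in~\cite{DFR,BDR}. For general bodies we know of no density result finer than the $C^2$ one in~\cite{BDLGT}. As far as we know, the statement on codimension is new even for $d=1$.

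Several ideas used below come from other settings. The closest in spirit is the work of Contreras and Mazzucchelli~\cite{CM}, who obtain a transverse homoclinic orbit to a minimal closed geodesic by a $C^\infty$-small perturbation. Gluing connecting orbits under a disconnectedness hypothesis goes back to Mather~\cite{Mather} and S\'er\'e~\cite{Sere}; see also~\cite{MR}, and~\cite{Angenent} for twist maps. Bernard and Contreras~\cite{BC} bounded the number of minimizing measures in generic families of Lagrangians, and Proposition~\ref{prop:countable} is an analogue for connecting orbits. The link between a coercive second variation and hyperbolicity is that of~\cite{AMB}. Changing the curvature at a reflection point to gain transversality is due to Donnay~\cite{Donnay}. Random perturbations are used as in the theory of prevalence~\cite{HSY}.

Section~\ref{sec:action} sets up the variational problem. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from Theorems~\ref{thm:criterion} and~\ref{thm:random}. The first of these is proved in section~\ref{sec:criterion}. The second is proved in section~\ref{sec:random}, using the perturbation results of section~\ref{sec:perturb}. Section~\ref{sec:affine} proves Theorem~\ref{thm:affine}.

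\section{Billiard trajectories and their action}\label{sec:action}

\subsection{Configurations and trajectories}

For $\phi\in\BB^2$ put
$$
\tau(s,s')=\|\phi(s)-\phi(s')\|,\qquad D=\max\tau,\qquad L=D-\tau\geq0 .
$$
We add the subscript $\phi$ only when needed. A \emph{configuration} is a sequence $x=(x_i)$ in $S$, indexed by an interval of $\Zz$ or by a finite cyclic group, with at least two terms. Its \emph{steps} are the pairs $(x_i,x_{i+1})$, and its \emph{action} is
$$
A(x)=\sum_iL(x_i,x_{i+1})\in[0,\infty].
$$
Partial derivatives of $A$, and the change in $A$ when finitely many points are moved, make sense even if $A=\infty$.

Suppose that consecutive points of $x$ are distinct. Let $v_i$ be the unit vector pointing from $\phi(x_i)$ to $\phi(x_{i+1})$, with $v_i=0$ if there is no such step, and put $z_i=v_{i-1}-v_i$. Then $\partial_iA=-\langle D\phi(x_i)\,\cdot\,,z_i\rangle$. We call $x$ a \emph{trajectory} if all these derivatives vanish. In that case each $z_i$ is a positive multiple of the outward normal.

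At an interior index this is the law of reflection. At an end of the index set it says that the chord is orthogonal to $\Gamma$, so that the billiard orbit continues by retracing itself. A trajectory is determined by two consecutive points, or by its point at an end.

If no small displacement of a single point lowers the action of $x$, then $x$ is a trajectory. Indeed, if $x_i=x_{i+1}$, then moving $x_i$ increases the length, because no three points of $\Gamma$ are collinear.

The Hessian $H=(\partial_i\partial_jA)$ of a trajectory is block tridiagonal. The block $\partial_i\partial_{i+1}A$ is the inner product of the projections of the two tangent vectors to $v_i^\perp$, divided by $\tau(x_i,x_{i+1})$. It is invertible, since chords are transverse to $\Gamma$. Hence
\begin{equation}\label{eq:two}
H\xi=0\ \text{ and }\ \xi_i=\xi_{i+1}=0\ \text{ for some } i\quad\Longrightarrow\quad\xi=0 .
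\end{equation}
Pairs of consecutive points are coordinates on the interior of the phase space. So along a bi-infinite trajectory the solutions of $H\xi=0$, the \emph{Jacobi fields}, correspond to the orbits of $Df$.

Finally, if $u\colon S\to\Rr^{d+1}$ vanishes at $x_i$ for all but finitely many $i$, summation by parts gives
\begin{equation}\label{eq:variation}
\sum_i\frac{d}{d\eps}\Big|_{\eps=0}\tau_{\phi+\eps u}(x_i,x_{i+1})=\sum_i\langle u(x_i),z_i\rangle .
\end{equation}

\subsection{Minimal transitions}\label{sec:transitions}

Let $E\subset S$ be the set of endpoints of diameters. A diameter is normal to $\Gamma$ at both ends, so each $c\in E$ has a unique $c^*\in E$ with $L(c,c^*)=0$. Let $\bar c$ be the trajectory with $\bar c_i=c$ for even $i$ and $\bar c_i=c^*$ for odd $i$.

Assume that $E$ is finite, and let $\rho>0$ be so small that the closed $\rho$-balls around its points are disjoint. By compactness there is $\kappa=\kappa(\rho)>0$ with the following property:
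\begin{equation}\label{eq:shadow}
\begin{gathered}
\text{along consecutive steps with $L<\kappa$, a configuration}\\
\text{stays $\rho$-close to a single sequence $\bar c$.}
\end{gathered}
\end{equation}
Thus a bi-infinite configuration of finite action is asymptotic to some $\bar a$ at $-\infty$ and to some $\bar b$ at $+\infty$. If $a\neq b$, we call it a \emph{transition} from $a$ to $b$. The case $b=a^*$ is allowed.

Let $\mu$ be the infimum of the actions of all transitions. A transition of action $\mu$ is \emph{minimal}. Shifts and the reversal $i\mapsto-i$ preserve minimal transitions. Let $Y\subset S$ consist of $E$ and all the points of all minimal transitions.

\begin{defn}\label{def:sep}
The body is \emph{separated} if $E$ is finite and distinct points of $E$ lie in distinct connected components of $Y$.
\end{defn}

In particular, a body is separated if $E$ is finite and $Y$ is countable.

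\begin{lemma}\label{lem:compact}
Let $E$ be finite. Then $0<\mu\leq D$, and the following hold.
\begin{enumerate}
\item Any sequence of transitions with actions tending to $\mu$ has a subsequence that, after shifts, converges uniformly to a minimal transition. Hence minimal transitions exist and $Y$ is compact.
\item Minimal transitions are trajectories and contain no point of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeating one point of $\bar a$ gives a transition of action $D$. By~\eqref{eq:shadow}, every transition has a step with $L\geq\kappa$. So $\kappa\leq\mu\leq D$.

Let $A(x^n)\to\mu$. The number of steps of $x^n$ with $L\geq\kappa$ is bounded. Along a subsequence, these steps form a fixed number of clusters of bounded length, whose mutual distances tend to infinity. On each complementary interval $x^n$ stays $\rho$-close to one sequence $\bar c$, and this sequence changes across some cluster.

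Shift that cluster to the origin and take a pointwise limit $x$. By Fatou's lemma $A(x)\leq\mu$. The two tails of $x$ are $\rho$-close to different sequences $\bar c$, so $x$ is a transition and $A(x)=\mu$. It follows that for every $T$
\begin{equation}\label{eq:tails}
\lim_{n\to\infty}\sum_{|i|\geq T}L(x^n_i,x^n_{i+1})=\sum_{|i|\geq T}L(x_i,x_{i+1}).
\end{equation}
The right side tends to $0$ as $T\to\infty$. So~\eqref{eq:shadow}, with $\rho$ arbitrarily small, gives uniform convergence. This proves (1).

No displacement of one point lowers the action of a minimal transition, so it is a trajectory. If it contained $c\in E$, we could insert $c^*,c$ after that point and obtain another minimal transition. This would be a trajectory containing a diameter, hence $2$-periodic, which is impossible.
\end{proof}

\subsection{Brake trajectories}\label{sec:brake}

Going back and forth along a finite trajectory $p$ gives a periodic trajectory $\hat p$, defined up to shift. The Hessian form of $\hat p$ is a sum of copies of that of $p$. So if $p$ has positive definite Hessian, then for some $c_0>0$
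\begin{equation}\label{eq:coercive}
\langle H_{\hat p}\,\xi,\xi\rangle\geq c_0\|\xi\|^2,\qquad\xi\in\ell^2 .
\end{equation}

\begin{defn}
A \emph{brake trajectory} is either a finite trajectory, or a trajectory $(x_i)_{i\leq n}$ such that $\sum_i\|x_i-\hat p_i\|^2<\infty$ for some finite trajectory $p$ with positive definite Hessian. It is \emph{degenerate} if its Hessian has a nonzero kernel in $\ell^2$.
\end{defn}

By~\eqref{eq:coercive}, the Hessian of an infinite brake trajectory is coercive on the vectors supported far enough to the left. These form a subspace of finite codimension. So the Hessian is a self-adjoint Fredholm operator.

\begin{lemma}\label{lem:horseshoe}
Let $x$ be an infinite nondegenerate brake trajectory with $H\geq0$. If $x$ is not part of its limit $\hat p$, then $f$ has a horseshoe.
\end{lemma}

\begin{proof}
If the periodic orbit $\hat p$ had a multiplier of modulus one, it would have a nonzero complex Jacobi field with $\|\xi_i\|$ periodic. Truncate this field to a long interval. Its Hessian form stays bounded while its norm tends to infinity, contradicting~\eqref{eq:coercive}. Hence $\hat p$ is hyperbolic. Its stable and unstable manifolds have dimension $d$, since $f$ is symplectic.

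Retracing $x$ from its end gives an orbit homoclinic to $\hat p$. Its Hessian form is the sum of two copies of that of $x$, so it is positive on every nonzero vector of $\ell^2$. A vector tangent to both invariant manifolds gives an exponentially decaying Jacobi field, on which this form vanishes. So that vector is zero, and the homoclinic orbit is transverse. By the Birkhoff--Smale theorem~\cite[Theorem 6.5.5]{KH}, a transverse homoclinic orbit to a hyperbolic periodic orbit yields a horseshoe.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

A $C^2$-small change of the body is a $C^1$-small change of $f$ on compact subsets of the interior of the phase space. Horseshoes persist under such changes~\cite[Theorem 18.2.1]{KH}, and robust chaos is an open condition by definition. So $\UU$ is $C^2$-open.

Let $\Phi\colon[0,1]^n\to\BB^r$ be continuous, where $n\geq0$. Analytic maps are dense in $C^r(S,\Rr^{d+1})$. Using a finite partition of unity on the cube, we approximate $\Phi$ uniformly by a continuous map $\Phi'\colon[0,1]^n\to\BB^r$ with values in a finite-dimensional space $F$ of analytic maps.

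The map $t\mapsto u_t\in C^r(S,\Rr^{d+1})$ is continuous, and every neighbourhood of $0$ in $[-1,1]^\Nn$ has positive measure. So there are arbitrarily $C^r$-small $u_t$ for which the conclusion of Theorem~\ref{thm:random} holds. For such $u_t$ the map $\Phi'+u_t$ takes values in $\BB^r$, and hence in $\UU$ by Theorems~\ref{thm:criterion} and~\ref{thm:random}. The case $n=0$ is the density of $\UU$. \qed

\section{Proof of Theorem~\ref{thm:criterion}}\label{sec:criterion}

\subsection{Itineraries}

Let $\phi$ be separated. Since $Y$ is compact, it splits into disjoint compact sets, each containing exactly one point of $E$. Choose pairwise disjoint closed neighbourhoods $V_c$, $c\in E$, of these sets, with $c\in V_c$. A configuration $x$ has \emph{itinerary} $\sigma=(\sigma_i)$ if $x_i\in V_{\sigma_i}$ for all $i$.

Fix a minimal transition $\gamma$, say from $a$ to $b$, and let $\omega$ be its itinerary. There is $T_0>0$ such that $\omega_i=\bar a_i$ for $i\leq-T_0$ and $\omega_i=\bar b_i$ for $i\geq T_0$. For even $m,n>T_0$ the \emph{block}
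$$
\omega[m,n]=(\omega_{-m},\dots,\omega_n)
$$
begins with $a$ and ends with $b$. Its \emph{centre} is the position of $\omega_0$.

Let $N>T_0$ be even. An itinerary is \emph{$N$-admissible} if it is a concatenation in which blocks with $m,n\geq N$ alternate with reversed such blocks, consecutive ones sharing their common end letter. It may be finite, infinite or cyclic.

A \emph{minimizer} for an itinerary and a body $\psi\in\BB^2$ is a configuration with that itinerary whose action $A_\psi$ cannot be lowered by moving finitely many points within their sets $V_{\sigma_i}$. End points may be moved too. For finite and cyclic itineraries, minimizers exist by compactness.

\begin{lemma}\label{lem:limit}
Let $N\to\infty$ and let $\psi_N\to\phi$ uniformly. Let $x^N$ be a minimizer for $\psi_N$ and an $N$-admissible itinerary, with an arbitrary position labelled $0$. Then a subsequence converges pointwise to a configuration $x$ with all its points in $Y$. If the centre of a block stays at bounded distance from $0$, then $x$ is a minimal transition.
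\end{lemma}

\begin{proof}
Pass to a subsequence along which index sets, itineraries and points converge. Cyclic index sets converge to $\Zz$. The inequalities that define a minimizer pass to the limit, so $x$ is a minimizer for $\phi$ and the limit itinerary.

If a centre stays at bounded distance from $0$, the limit itinerary is that of a shift of $\gamma$ or of its reversal. Otherwise it is that of some $\bar c$, on $\Zz$ or on a half-line. Call this model configuration $y$.

Replacing $x$ by $y$ on $[-T,T]$ shows that the action of $x$ on this interval is at most $A(y)+2D$. So $A(x)<\infty$. Since $V_c\cap E=\{c\}$ for all $c$, the configurations $x$ and $y$ have the same asymptotics. The cost of the connecting steps in the same replacement therefore tends to $0$ as $T\to\infty$, and $A(x)\leq A(y)$. In the first case $x$ is a minimal transition. In the second $A(x)=0$, and all points of $x$ lie in $E$.
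\end{proof}

\begin{corollary}\label{cor:interior}
If $N$ is large and $\psi\in\BB^2$ is uniformly close enough to $\phi$, then every minimizer for $\psi$ and an $N$-admissible itinerary has all its points in the interiors of the sets $V_c$. Hence it is a trajectory of $\psi$, and its Hessian is positive semidefinite.
\end{corollary}

\begin{proof}
Otherwise, label by $0$ a position at which the minimizer lies in $\bigcup_c\partial V_c$. This compact set misses $Y$, contradicting Lemma~\ref{lem:limit}.
\end{proof}

\subsection{Entropy and periodic orbits}

Fix $N$ as in Corollary~\ref{cor:interior}. Consider a body in $\BB^2$ that is Hausdorff close to $Q_\phi$. Composing $\phi$ with the radial projection from a fixed interior point, we parametrize its boundary by an embedding $\psi$ uniformly close to $\phi$.

The blocks $\omega[N,N+2]$ and $\omega[N+2,N]$ both have $2N+2$ steps. They are different words, because $a\neq b$. Using them and their reversals we form $2^{2j}$ different cyclic $N$-admissible itineraries of length $n=2j(2N+2)$. By Corollary~\ref{cor:interior}, each is realized by a fixed point of $f^n_\psi$. Thus $P_n(\psi)\geq2^{2j}$.

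The orbits of $f_\psi$ with all reflection points in $\psi(\bigcup_cV_c)$ form a compact invariant set. The itinerary maps it continuously onto a subshift of $E^\Zz$ with at least $2^{2j}$ words of length $n$. Hence $\phi$ is robustly chaotic, with $h=\log2/(2N+2)$. \qed

\section{Perturbing families of bodies}\label{sec:perturb}

Fix $F$ as in Theorem~\ref{thm:random}, and let $k=\dim F$. We identify polynomial maps with finitely supported sequences in $\Rr^\Nn$, through the basis $(e_j)$.

\begin{lemma}\label{lem:null}
Let $\ZZ$ be a Borel subset of a Polish space and let $t\colon\ZZ\to[-1,1]^\Nn$ be continuous. Suppose that for each point of $\ZZ$ there are a neighbourhood $\NN\subset\ZZ$ and a finite-dimensional space $W\neq0$ of polynomial maps such that $t(\NN)$ meets each coset of $W$ in a Lebesgue null set. Then $t(\ZZ)$ has probability zero.
\end{lemma}

\begin{proof}
We may take each $\NN$ open in $\ZZ$, and countably many of them cover $\ZZ$. Continuous images of Borel sets are universally measurable~\cite[Theorem 21.10]{Kechris}. So Fubini's theorem applies, and shows that each $t(\NN)$ is null.
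\end{proof}

\subsection{Degenerate brake trajectories}

Let $x^1,\dots,x^m$ be a list of brake trajectories. An index $i$ of $x^j$ is \emph{private} if $x^j_i$ has a neighbourhood containing no other term of $x^j$ and no term of $x^1,\dots,x^{j-1}$. The list is \emph{independent} if every $x^j$ has two consecutive private indices.

\begin{proposition}\label{prop:degenerate}
For almost every $t$, no body in $(u_t+F)\cap\BB^2$ has an independent list of $k+1$ degenerate brake trajectories.
\end{proposition}

\begin{proof}
Let $m=k+1$. Consider the tuples $(\theta,t,x^1,\dots,x^m)$, where $\theta\in F$, $\phi=\theta+u_t\in\BB^2$, and the $x^j$ form such a list. We record an infinite trajectory $x$ by the pair $(p,x-\hat p)$, whose second entry lies in $\ell^2$. Fix the index sets, the lengths and phases of the limits, and the dimensions of the kernels. There are countably many such choices, and each defines a Borel set $\ZZ$ in a Polish space. We check the hypothesis of Lemma~\ref{lem:null} at a given tuple.

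\smallskip
\emph{Local equations.} Let $X=C^6(S,\Rr^{d+1})$, and let $x$ be one of the trajectories. Choose a chart around each of its points. If $x$ is finite, let $\xi_i$ be the coordinate of the $i$-th point.

If $x$ is infinite, the implicit function theorem continues $p$ to a locally unique trajectory $p(\phi)$, of class $C^5$ in $\phi\in X$. For $i$ far enough to the left, use charts around $\hat p_i$ chosen periodically, and write the $i$-th point as $\hat p_i(\phi)+\xi_i$. For the other $i$, let $\xi_i$ be the coordinate itself.

In both cases $G(\phi,\xi)=(\partial_iA_\phi)_i$ is a $C^2$ map from an open subset of $X\times\ell^2$ to $\ell^2$. Indeed, apart from finitely many, its components are $C^5$ functions of $(\phi,\xi_{i-1},\xi_i,\xi_{i+1})$ that depend periodically on $i$ and vanish at $\xi=0$. The operator $H=\partial_\xi G$ is self-adjoint and Fredholm.

Let $K\neq0$ be the kernel of $H$ at the given tuple. Near that tuple, write $H$ in blocks according to $K\oplus K^\perp$ and put
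$$
g=\tr\big(H_{11}-H_{12}H_{22}^{-1}H_{21}\big).
$$
This $C^1$ function vanishes whenever $\dim\ker H=\dim K$. At the given tuple its variation is $\dot g=\tr\dot H_{11}$. So nearby tuples in $\ZZ$ satisfy $(G,g)=0$.

\smallskip
\emph{Surjectivity.} Let $i,i+1$ be private indices of $x$. Vary $\phi$ by a smooth map $u$ that vanishes at $x_i$ and $x_{i+1}$ and is supported very near these points. This does not move $p$.

By~\eqref{eq:variation}, $\dot G_l=-\langle Du(x_l)\,\cdot\,,z_l\rangle$ for $l=i,i+1$, and the other components vanish. Since $z_l\neq0$, these two components can be prescribed freely. By~\eqref{eq:two}, no nonzero vector of $K$ is orthogonal to all such $\dot G$. Together with the range $K^\perp$ of $H$, they therefore span $\ell^2$.

If $Du$ also vanishes at the two points, then $\dot G=0$ and
$$
\langle\dot H\xi,\xi\rangle=-\sum_{l=i,i+1}\langle D^2u(x_l)(\xi_l,\xi_l),z_l\rangle .
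$$
Choose both quadratic forms in this sum positive definite. Then $\dot g\neq0$, again by~\eqref{eq:two}. So the derivative of $(G,g)$ is onto $\ell^2\times\Rr$, using only $\xi$ and such maps $u$.

Let $\Psi$ collect the maps $(G,g)$ of $x^1,\dots,x^m$. The variations used for $x^j$ do not affect the equations of $x^1,\dots,x^{j-1}$. Solving successively for $j=1,\dots,m$, we see that $D\Psi$ is onto.

\smallskip
\emph{Counting dimensions.} The derivative of $\Psi$ in $(\xi^1,\dots,\xi^m)$ is Fredholm of index $-m$, and polynomial maps are dense in $X$. So $D\Psi$ is still onto when $u$ is restricted to a suitable finite-dimensional space $W$ of polynomial maps. This remains true on a neighbourhood $\NN$ of the given tuple.

For fixed $t$, consider the regular zeros of
$$
(\theta,w,\xi^1,\dots,\xi^m)\longmapsto\Psi(\theta+u_t+w,\xi^1,\dots,\xi^m),\qquad\theta\in F,\ w\in W .
$$
They form a separable $C^1$ manifold of dimension $k+\dim W-m<\dim W$. Its projection to $W$ is null, and contains every $w$ with $t+w\in t(\NN)$.
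\end{proof}

We use two facts about an analytic function $g$ on a compact analytic manifold, with nonempty zero set $Z$; see~\cite{BM}. First, $Z$ has finitely many connected components. Second, the \L ojasiewicz inequality $|g|\geq c\dist(\cdot,Z)^\beta$ holds for some $c,\beta>0$. We apply both to $D^2-\tau^2$ on $S\times S$.

\begin{corollary}\label{cor:finite}
For almost every $t$, every body in $(u_t+F)\cap\BB^2$ has finitely many diameters.
\end{corollary}

\begin{proof}
Such a body is analytic. If it has infinitely many diameters, then by the first fact infinitely many of them are non-isolated zeros of $L$. These are degenerate brake trajectories with one step. Distinct diameters have no common endpoint, so any $k+1$ of them are independent.
\end{proof}

\subsection{Counting minimal transitions}

\begin{proposition}\label{prop:countable}
For almost every $t$, the set $Y$ is countable for every body in $(u_t+F)\cap\BB^2$.
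\end{proposition}

\begin{proof}
By Corollary~\ref{cor:finite} we need only consider bodies with $E$ finite. For such a body the \L ojasiewicz inequality gives an integer $M\geq2$ with
\begin{equation}\label{eq:loj}
L(s,s')\geq M^{-M}\min_{c\in E}\big(\|s-c\|+\|s'-c^*\|\big)^M,\qquad s,s'\in S .
\end{equation}
It suffices to treat each value of $M$ and of $\#E$ separately. List $E$ as $(c_1,c_1^*,c_2,c_2^*,\dots)$. The \emph{data} of $\phi=\theta+u_t$ are $\theta$, this list, and the $(M-1)$-jets of $\phi$ at the points of the list. The data range over a manifold whose dimension $q$ depends only on $k$, $d$, $M$ and $\#E$. Put
$$
m=q(M+1)+1 .
$$

Let $\ZZ$ be the set of tuples $\zeta=(\theta,t,E,\mu,x^0,\dots,x^m)$ with these properties:
\begin{itemize}
\item $\phi=\theta+u_t$ lies in $\BB^2$, has $E_\phi=E$ and $\mu_\phi=\mu$, and satisfies~\eqref{eq:loj};
\item each $x^j$ is a minimal transition with a point that lies on none of $x^0,\dots,x^{j-1}$.
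\end{itemize}
We use the product topology on $S^\Zz$. The number $\mu_\phi$ is the infimum of the actions of finite configurations that join distinct points of $E$ in an even number of steps. So it is upper semicontinuous in $(\phi,E)$, and $\ZZ$ is Borel. Every body with $Y$ uncountable gives such a tuple. We check the hypothesis of Lemma~\ref{lem:null} at a given $\zeta_*\in\ZZ$, whose entries we mark by a lower star.

\smallskip
\emph{The space $W$.} Let $X_0\subset C^M(S,\Rr^{d+1})$ consist of the maps with zero $(M-1)$-jet at $E_*$. By~\eqref{eq:loj} and the finiteness of the action,
$$
\lambda_j(w)=\sum_{i\in\Zz}\langle w(x^j_{*,i}),z^j_{*,i}\rangle,\qquad j=0,\dots,m,
$$
are bounded linear functionals on $X_0$.

They are linearly independent. To see this, take a point of $x^j_*$ outside the closed set formed by $E_*$ and $x_*^0,\dots,x_*^{j-1}$. Let $w$ be the outward normal multiplied by a nonnegative bump function concentrated there. Then $\lambda_j(w)>0$, while $\lambda_l(w)=0$ for $l<j$.

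Since $X_0$ is closed and of finite codimension, the polynomial maps in $X_0$ are dense in it. So there is an $m$-dimensional space $W\subset X_0$ of polynomial maps on which
$$
|w|=\max_{1\leq j\leq m}|\lambda_j(w)-\lambda_0(w)|
$$
is a norm.

\smallskip
\emph{The neighbourhood $\NN$.} Fix charts around the points of $E_*$, in which jets are measured. By Taylor's formula and~\eqref{eq:loj}, there is $C_0$ such that for all $\zeta$ near $\zeta_*$
\begin{equation}\label{eq:taylor}
\|w(s)\|\leq C_0\|j^{M-1}_Ew\|+C_0|w|\,L(s,s'),\qquad w\in W,\quad s,s'\in S .
\end{equation}
Fix a small $\rho$, and choose $0<\eta<1/(16C_0)$ so small that~\eqref{eq:shadow} holds with $\kappa=\eta$ for all $\zeta$ near $\zeta_*$. This is possible by~\eqref{eq:loj}.

Next choose $T_1$, and then a small neighbourhood $\NN$ of $\zeta_*$, so that for all $\zeta\in\NN$, all $j$ and all $w\in W$
\begin{equation}\label{eq:T1}
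\sum_{|i|>T_1}L(x^j_i,x^j_{i+1})<\eta,\qquad
\Big|\sum_{|i|\leq T_1}\langle w(x^j_i),z^j_i\rangle-\lambda_j(w)\Big|\leq\frac{|w|}8 .
\end{equation}
The first sum equals $\mu$ minus a finite sum, so it does depend continuously on $\zeta$. Below, $C$ denotes constants that are uniform on $\NN$.

\smallskip
\emph{A H\"older estimate.} Let $\zeta,\zeta'\in\NN$ satisfy $t'-t=w\in W$, and let $\delta\in(0,1]$ be any upper bound for the distance between their data. We claim that
\begin{equation}\label{eq:holder}
|w|\leq C\delta^{1/(M+1)} .
\end{equation}
We have $\phi'-\phi=w+\theta'-\theta$, and the embeddings are bounded in $C^M$ on $\NN$. Hence $\|j_E^{M-1}w\|\leq C\delta$. Also $|D'-D|\leq C\delta$, because $D=\|\phi(c_1)-\phi(c_1^*)\|$.

Let $x=x^j$, a transition from $a$ to $b$ say, and let $T>T_1$ be an integer. By~\eqref{eq:T1} there are $i_-\in[-2T,-T)$ and $i_+\in(T,2T]$ at which $L(x_i,x_{i+1})<\eta/T$. By~\eqref{eq:loj} and~\eqref{eq:shadow}, the points $x_{i_-}$ and $x_{i_+}$ are within $CT^{-1/M}$ of $\bar a_{i_-}$ and $\bar b_{i_+}$ respectively.

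Let $a',b'\in E'$ be the points corresponding to $a,b$. Replace $x$ by $\overline{a'}$ for $i\leq i_-$ and by $\overline{b'}$ for $i\geq i_+$. The result is a transition for $\phi'$, so
$$
\mu'\leq\sum_{i_-\leq i<i_+}L'(x_i,x_{i+1})+C(T^{-1/M}+\delta).
$$
The length of a vector is at least its component along $v_i$. Therefore
$$
L'(x_i,x_{i+1})\leq L(x_i,x_{i+1})-\langle w(x_{i+1})-w(x_i),v_i\rangle+C\delta .
$$
Insert this and sum by parts. By~\eqref{eq:T1}, the terms involving $w(x_i)$ with $|i|\leq T_1$ contribute at most $-\lambda_j(w)+|w|/8$. Each other such term, including the two end terms, is at most $2\|w(x_i)\|$. By~\eqref{eq:taylor} and~\eqref{eq:T1}, together they contribute at most $CT\delta+|w|/8$. Thus
$$
\mu'-\mu+\lambda_j(w)\leq\frac{|w|}4+C\big(T\delta+T^{-1/M}\big).
$$
Take $T=T_1+\lceil\delta^{-M/(M+1)}\rceil$, and repeat the argument with $\zeta$ and $\zeta'$ exchanged. We obtain
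$$
|\mu'-\mu+\lambda_j(w)|\leq\frac{|w|}4+C\delta^{1/(M+1)},\qquad j=0,\dots,m .
$$
Comparing each $j$ with $j=0$ gives $|w|\leq|w|/2+2C\delta^{1/(M+1)}$, which proves~\eqref{eq:holder}.

By~\eqref{eq:holder}, the intersection of $t(\NN)$ with a coset of $W$ is the image of a subset of $\Rr^q$ under a map that is H\"older with exponent $1/(M+1)$. Its Hausdorff dimension is at most $q(M+1)<\dim W$, so it is null.
\end{proof}

\section{Proof of Theorem~\ref{thm:random}}\label{sec:random}

Take $t$ satisfying the conclusions of section~\ref{sec:perturb}, and let $\phi\in(u_t+F)\cap\BB^2$. Then $E$ is finite and $Y$ is countable, so $\phi$ is separated. It remains to find a horseshoe. We use the notation of section~\ref{sec:criterion}, with $\psi=\phi$.

\subsection{Minimizers with a long last block}

\begin{lemma}\label{lem:avoid}
If $N$ is large, then for every even $n\geq N$ the minimizers for $\omega[N,n]$ contain no point of $E$.
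\end{lemma}

\begin{proof}
For the indices $|i|\leq T_0$ this follows from Lemmas~\ref{lem:limit} and~\ref{lem:compact}(2). Suppose that $x_i\in E$ with $i>T_0$, so that $x_i=\bar b_i$. If $i<n$, replacing the later points by those of $\bar b$ shows that the later steps have zero action. If $i=n$, the last chord is the normal at a point of $E$.

In both cases the trajectory $x$ contains a diameter, so it is $2$-periodic. This contradicts $\omega_{-N}=a\neq b=\omega_n$. The case $i<-T_0$ is symmetric.
\end{proof}

Fix $N$ for which Corollary~\ref{cor:interior} and Lemma~\ref{lem:avoid} hold.

\begin{lemma}\label{lem:private}
For each even $n\geq N$, let $x^n$ be a brake trajectory that is a minimizer for an $N$-admissible itinerary ending with $\omega[N,n]$. Index this last block by $-N,\dots,n$. Suppose that for some open set $O\supset E$ the number of indices $i<T_0$ with $x_i^n\in O$ is bounded independently of $n$. Then for all large $n$ the trajectory $x^n$ meets $O$ and is nondegenerate.
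\end{lemma}

\begin{proof}
Write $x=x^n$. Replacing the points after $x_{T_0}$ by those of $\bar b$ shows that $(x_{T_0},\dots,x_n)$ has action at most $D$. So all but a bounded number of these points lie in $O$.

We claim that these points are pairwise distinct. Suppose that $x_i=x_j$ with $T_0\leq i<j\leq n$. Then $\bar b_i=\bar b_j$, so $j-i$ is even. Reversing the loop $x_i,\dots,x_j$ changes neither the itinerary nor the action. It therefore gives another minimizer, which is a trajectory. This trajectory shares $x_{i-1}$ and $x_i$ with $x$, so it equals $x$.

Hence $x_{l-1}=x_{l+1}$ for $l=(i+j)/2$, and the reflection at $x_l$ is orthogonal. The reflection at $x_n$ is orthogonal as well. So the whole of $x$ goes back and forth along $x_l,\dots,x_n$, and has the itinerary of $\bar b$. This contradicts $\omega_{-N}=a$, and proves the claim.

Suppose now that $x^n$ is degenerate for infinitely many $n$, and that we have chosen an independent list, possibly empty, of such trajectories. Each of them has only finitely many terms in $O$. Consider the indices $i\in[T_0,n]$ for which $x^n_i$ lies outside $O$, or on a trajectory of the list, or equals $x^n_l$ for some $l<T_0$. By the claim and the hypothesis, their number is bounded independently of $n$.

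The other indices in $[T_0,n]$ are private, and for large $n$ two of them are consecutive. So the list can be extended indefinitely, contradicting Proposition~\ref{prop:degenerate}.
\end{proof}

\subsection{A hyperbolic periodic orbit}

For each even $n\geq N$ choose a minimizer for the single block $\omega[N,n]$, taking a degenerate one whenever possible. Apply Lemma~\ref{lem:private} with $O=S$. We find a block $\beta=\omega[N,n_0]$ all of whose minimizers have positive definite Hessian.

These minimizers are isolated and form a compact set $\mathcal P$, so $\mathcal P$ is finite. Let $\nu$ be their action. By nondegeneracy and compactness there is $c_1>0$ such that
\begin{equation}\label{eq:excess}
A(y)-\nu\geq c_1\dist(y,\mathcal P)^2
\end{equation}
for every configuration $y$ with itinerary $\beta$. By Lemma~\ref{lem:avoid}, there are an open set $O\supset E$ and $\eps>0$ such that $y$ avoids $O$ whenever $A(y)-\nu<\eps$. The same holds for the reversed block $\beta^{-1}$ and the reversed minimizers.

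\subsection{A transverse homoclinic orbit}

For even $n\geq N$, consider the itinerary
$$
\cdots\beta\,\beta^{-1}\,\beta\,\beta^{-1}\,\omega[N,n].
$$
For a configuration $x$ with this itinerary, let $y^0$ be its part in the last block. Let $y^1,y^2,\dots$ be its parts in the preceding blocks, counted from right to left. Define
$$
\tilde A(x)=A(y^0)+\sum_{j\geq1}\big(A(y^j)-\nu\big).
$$
All terms are nonnegative and continuous. So $\tilde A$ is lower semicontinuous on a compact product space, and attains its minimum at some $x^n$.

To bound the minimum, go back and forth along an element of $\mathcal P$ up to the index $-N$, and then follow $\gamma$. This gives $\tilde A(x^n)\leq D+\mu$. As the minimum is finite, $x^n$ is a minimizer for its itinerary. By Corollary~\ref{cor:interior}, it is a trajectory with $H\geq0$.

By~\eqref{eq:excess}, the distances from the parts $y^j$ of $x^n$ to $\mathcal P$, or to its reversal, are square summable. Distinct elements of $\mathcal P$ have distinct first points and distinct last points, since an end point determines a trajectory. Consecutive parts share an end point. So for large $j$ they are all close to the same $p\in\mathcal P$ or to its reversal, and $x^n$ is a brake trajectory with limit $\hat p$.

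At most $(D+\mu)/\eps$ of the parts $y^j$, $j\geq1$, meet $O$. Hence Lemma~\ref{lem:private} applies, and for large $n$ the trajectory $x^n$ is nondegenerate and meets $O$. Since $\hat p$ avoids $O$, the trajectory $x^n$ is not part of $\hat p$. Lemma~\ref{lem:horseshoe} now gives a horseshoe. \qed

\section{Proof of Theorem~\ref{thm:affine}}\label{sec:affine}

\subsection{Thin bodies}

In this section we regard configurations as lying on the boundary $\Gamma$ of $Q$. Take a nonzero linear functional, and let $a$ and $b$ be the points of $Q$ where it is largest and smallest. Choose affine coordinates $(h,y)\in\Rr\times\Rr^d$, with $h$ an affine function of that functional, such that $a=(1,0)$ and $b=(-1,0)$. On $\Gamma\setminus\{a,b\}$ put
$$
\chi(h,y)=\frac{\|y\|^2}{1-h^2},\qquad R=\sup\chi .
$$
Positive curvature at $a$ and $b$ gives $R<\infty$. Up to translation, the bodies
$$
Q_\eps=\{(h,\eps y)\colon(h,y)\in Q\}\subset\Rr^{d+1}
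$$
are linear images of $Q$.

\begin{lemma}\label{lem:thin}
Let $|h_0|<1$ and $R'<R$. For small $\eps$, the only diameter of $Q_\eps$ is $[a,b]$, and no minimal transition passes through a point $(h_0,\eps y)$ with $\chi(h_0,y)\leq R'$.
\end{lemma}

\begin{proof}
The body $Q_\eps$ lies in the spheroid $h^2+\|y\|^2/(R\eps^2)\leq1$. For small $\eps$ this spheroid has major axis $[a,b]$ and foci $o_\pm=(\pm c,0)$, where $c=\sqrt{1-R\eps^2}$. So $[a,b]$ is the only diameter, $D=2$, and
\begin{equation}\label{eq:foci}
\|p-o_+\|+\|p-o_-\|\leq2,\qquad p\in Q_\eps .
\end{equation}
For a fixed $(h,y)\in\Gamma\setminus\{a,b\}$ and $p=(h,\eps y)$, the transition $\dots b,a,p,b,a\dots$ has action
$$
4-\|p-a\|-\|p-b\|=2-\eps^2\chi(h,y)+O(\eps^4).
$$
Hence $\mu\leq2-\eps^2R+o(\eps^2)$.

Now let $(p_i)$ be any transition with $p_0=(h_0,\eps y)$ and $\chi(h_0,y)\leq R'$. For $i\geq0$ let $o_i$ be the focus nearer to $\lim_{j\to\infty}p_{i+1+2j}$. These foci alternate. Use $\|p_{i+1}-p_i\|\leq\|p_i-o_i\|+\|o_i-p_{i+1}\|$ and~\eqref{eq:foci} to get
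$$
\sum_{i=0}^{n-1}\|p_{i+1}-p_i\|\leq\|p_0-o_0\|+2(n-1)+\|p_n-o_{n-1}\| .
$$
The last term tends to $1-c$. So the forward half has action at least $1+c-\|p_0-o_0\|$. Because $(p_i)$ is a transition, the backward half satisfies the same bound with the other focus. For small $\eps$ we have $c>|h_0|$, and the total action is at least
$$
2+2c-\|p_0-o_+\|-\|p_0-o_-\|\geq2-\frac{c\,\eps^2\|y\|^2}{c^2-h_0^2}\geq2-\eps^2R'-o(\eps^2),
$$
uniformly in $y$. This exceeds $\mu$ for small $\eps$.
\end{proof}

\subsection{Proof of part (1)}

Suppose that no linear image of $Q$ is robustly chaotic. If the maximum of $\chi$ on a section $\{h=h_0\}$ were less than $R$, then by Lemma~\ref{lem:thin} this section would miss $Y$ for small $\eps$. The body $Q_\eps$ would be separated, contradicting Theorem~\ref{thm:criterion}.

So the maximum of $\|y\|^2/(1-h^2)$ over the section of $Q$ at height $h$ does not depend on $h$. We may change $y$ by any invertible linear map. Passing to a limit, we conclude that the same is true of $\lambda(y)^2/(1-h^2)$ for every linear functional $\lambda$.

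Let $\pi$ be the orthogonal projection to a $2$-plane, and let $Q'=\pi Q$. Given a unit vector $v$ in this plane, apply the above to the functional $\langle v,\cdot\rangle$. Let $\lambda$ be an affine function on the plane that vanishes at $\pi a$ and $\pi b$, scaled so that $\lambda^2$ has maximum $1$ on $Q'\cap\{h=0\}$. Then $\lambda\circ\pi$ is a linear function of $y$. So on each chord of $Q'$ at height $h$, the maximum of $\lambda^2$ is $1-h^2$.

The ellipse $C_v=\{h^2+\lambda^2=1\}$ therefore meets $\partial Q'$ at every height, and hence in a set of positive length. Distinct ellipses share at most four points, and $\partial Q'$ has finite length. So only countably many distinct ellipses $C_v$ occur. Since $C_v$ depends continuously on $v$, it is constant. It contains $\pi a$, which runs over all of $\partial Q'$ as $v$ varies. Thus $Q'$ is an ellipse.

On each $2$-plane, the support function of $Q$ is therefore a linear function plus the square root of a positive definite quadratic form. Hence its odd part is linear on $\Rr^{d+1}$, and the square of its even part satisfies the parallelogram law. So $Q$ is an ellipsoid. \qed

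\subsection{Proof of part (2)}

Let $d=1$ and let $Q$ be analytic. After a similarity, we may take $(h,y)$ to be Euclidean coordinates in which $[a,b]$ is a diameter of $Q$. Identify the boundaries of all $Q_\eps$ with $\Gamma$. For two points at heights $h$ and $h'$,
$$
4-\tau_\eps^2=\eps^2(4-\tau_1^2)+(1-\eps^2)\big(4-(h-h')^2\big),
$$
and both terms are nonnegative for $0<\eps<1$. For these $\eps$ it follows that $E=\{a,b\}$, that the zeros of $L_\eps$ are nondegenerate minima, and that $L_{\eps'}/L_\eps\to1$ uniformly as $\eps'\to\eps$.

Let $B(\eps,s)$ be the infimum of the actions of the transitions from $a$ to $b$ with $x_0=s$. The functions $B$ and $\mu_\eps$ are continuous, and $B(\eps,s)\geq\mu_\eps$. For $s\notin E$, Lemma~\ref{lem:compact} shows that equality holds exactly when $s\in Y_\eps$. In that case the minimizing transition is unique: the past of one followed by the future of another is again minimal, hence a trajectory.

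\begin{lemma}\label{lem:analytic}
If $s_0\in Y_{\eps_0}\setminus E$, then $B$ is analytic near $(\eps_0,s_0)$.
\end{lemma}

\begin{proof}
Let $x$ be the minimizing transition. As $(\eps,s)\to(\eps_0,s_0)$, transitions whose actions are within $o(1)$ of the infimum $B(\eps,s)$ form a minimizing sequence for $\eps_0$. The shifts in Lemma~\ref{lem:compact} are bounded, because $s_0\notin E$. By uniqueness, these transitions converge uniformly to $x$. By~\eqref{eq:tails} and the nondegeneracy of the diameter, they converge in $\ell^2$. So $B$ can be computed in an arbitrarily small $\ell^2$-neighbourhood of $x$, where the action is analytic in all variables.

The Hessian of $x$ is positive semidefinite, and it is Fredholm as in section~\ref{sec:brake}. Suppose that its form vanishes on a vector $\xi$ with $\xi_0=0$. Then it vanishes on each of the two halves of $\xi$, extended by zero. These halves thus lie in the kernel, and they are zero by~\eqref{eq:two}. So the Hessian is coercive on $\{\xi_0=0\}$, and the analytic implicit function theorem proves the lemma.
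\end{proof}

Let $Z$ be the set of $\eps\in(0,1)$ for which $Y_\eps$ is uncountable. We claim that $Y_\eps=\Gamma$ for $\eps\in Z$. Every minimal transition meets both arcs of $\Gamma\setminus E$. Otherwise the $y$-component of $v_i$ would be strictly monotone in $i$, whereas it tends to $0$ at both ends.

For $\eps\in Z$ there are uncountably many minimal transitions up to shift and reversal, and by uniqueness they are pairwise disjoint. So $Y_\eps$ has an accumulation point inside each arc. By Lemma~\ref{lem:analytic}, the set of such points is open and closed in the arc. This proves the claim.

Let $\eps_0\in(0,1)$ be an accumulation point of $Z$. By continuity $Y_{\eps_0}=\Gamma$. By Lemma~\ref{lem:compact}, there is a union $I$ of two nontrivial compact arcs in $\Gamma\setminus E$ that meets every minimal transition for every $\eps$ near $\eps_0$. By Lemma~\ref{lem:analytic}, $B$ is analytic on $J\times I$ for a small open interval $J\ni\eps_0$.

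For $s,s'\in I$, the difference $B(\eps,s)-B(\eps,s')$ vanishes on $Z\cap J$, and hence on $J$. So for each $\eps\in J$ the function $B(\eps,\cdot)$ is constant on $I$. The constant is $\mu_\eps$, by the choice of $I$. Thus $J\subset Z$.

It follows that $Z$ is either discrete or all of $(0,1)$. In the second case Lemma~\ref{lem:thin} gives $\chi\equiv R$, so $Q$ is an ellipse, which is excluded. Hence $Q_\eps$ is separated for values of $\eps$ arbitrarily close to $1$.

These bodies are robustly chaotic by Theorem~\ref{thm:criterion}. They also have horseshoes, since a $C^2$ diffeomorphism of a compact surface with positive topological entropy has a hyperbolic periodic point with a transverse homoclinic point~\cite[Corollary 4.3]{Katok}. Applying this to each linear image of $Q$ gives density in $\GL(2,\Rr)$. Openness was shown in section~\ref{sec:main}. \qed

\begin{thebibliography}{99}

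\bibitem{Angenent} S.~B. Angenent, A remark on the topological entropy and invariant circles of an area preserving twistmap, in \emph{Twist mappings and their applications}, IMA Vol. Math. Appl. 44, Springer, 1992.

\bibitem{AMB} S.~Aubry, R.~S. MacKay and C.~Baesens, Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models, \emph{Phys. D} 56 (1992).

\bibitem{BFLS} I.~Baldom\'a, A.~Florio, M.~Leguil and T.~M.-Seara, Chaoticity of generic analytic convex billiards, arXiv:2605.19897 (2026).

\bibitem{BC} P.~Bernard and G.~Contreras, A generic property of families of Lagrangian systems, \emph{Ann. of Math.} 167 (2008).

\bibitem{BDLGT} M.~Bessa, G.~Del Magno, J.~Lopes Dias, J.~P. Gaiv\~ao and M.~J. Torres, Billiards in generic convex bodies have positive topological entropy, \emph{Adv. Math.} 442 (2024), 109592.

\bibitem{BM} E.~Bierstone and P.~D. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988).

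\bibitem{BDR} S.~Bolotin, A.~Delshams and R.~Ram\'irez-Ros, Persistence of homoclinic orbits for billiards and twist maps, \emph{Nonlinearity} 17 (2004).

\bibitem{Cheng} J.~Cheng, Variational approach to homoclinic orbits in twist maps and an application to billiard systems, \emph{Z. Angew. Math. Phys.} 55 (2004).

\bibitem{CM} G.~Contreras and M.~Mazzucchelli, Closed geodesics and the first Betti number, \emph{Proc. Amer. Math. Soc.} (2025).

\bibitem{DFR} A.~Delshams, Yu.~Fedorov and R.~Ram\'irez-Ros, Homoclinic billiard orbits inside symmetrically perturbed ellipsoids, \emph{Nonlinearity} 14 (2001).

\bibitem{CKP} M.~J. Dias Carneiro, S.~Oliffson Kamphorst and S.~Pinto-de-Carvalho, Periodic orbits of generic oval billiards, \emph{Nonlinearity} 20 (2007).

\bibitem{Donnay} V.~J. Donnay, Creating transverse homoclinic connections in planar billiards, \emph{J. Math. Sci.} 128 (2005).

\bibitem{HSY} B.~R. Hunt, T.~Sauer and J.~A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

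\bibitem{Katok} A.~Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).

\bibitem{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{Kechris} A.~S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{Mather} J.~N. Mather, Variational construction of connecting orbits, \emph{Ann. Inst. Fourier} 43 (1993).

\bibitem{MR} P.~Montecchiari and P.~H. Rabinowitz, On the existence of multi-transition solutions for a class of elliptic systems, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016), 199--219.

\bibitem{OAI} OpenAI, Rigidity of smooth billiards with a continuous caustic collar, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Sere} \'E.~S\'er\'e, Looking for the Bernoulli shift, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993).

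\bibitem{XZ} Z.~Xia and P.~Zhang, Homoclinic points for convex billiards, \emph{Nonlinearity} 27 (2014).

\end{thebibliography}

\end{document}
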